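# Unconditional stability of lens rigidity and of the non-abelian X-ray transform in dimension ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of a Riemannian metric $g$ and a matrix potential $\Phi$ from lens data and non-abelian X-ray data. In dimension $\ge3$, uniqueness is known under a convex foliation condition. The known stability estimates under this condition concern potentials or conformal factors, and they assume a priori bounds on the unknown. We prove a Lipschitz estimate for general metrics and potentials that assumes no such bounds: every smooth pair whose data are $C^k$-close to those of $(g_0,\Phi_0)$ is $C^r$-close to $(g_0,\Phi_0)$, up to a diffeomorphism. Partial data and conjugate points are allowed. The proof takes the curvature tensor as the unknown and replaces layer stripping by a continuity argument in the depth.

## 1. Introduction

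Let $(M,g)$ be a compact, connected, non-trapping Riemannian manifold of dimension $d\ge3$ with strictly convex boundary, and let $\Phi\in C^\infty(M,\mathbb C^{m\times m})$. A geodesic $\gamma$ entering at $(x,v)$ leaves $M$ after a time $\tau(x,v)$, with position and velocity $\alpha(x,v)$. Solving
$$\dot U+\Phi(\gamma(t))U=0,\qquad U(\tau)=\mathrm{id},$$
gives the non-abelian X-ray transform $C_\Phi(x,v)=U(0)$. We study the recovery of $(g,\Phi)$ from
$$\mathcal L(g,\Phi)=(\alpha,\tau,C_\Phi).$$
For $\Phi=0$ this is the lens rigidity problem of travel time tomography. For known $g$ it is non-abelian X-ray tomography.

Stability estimates for these problems are usually *conditional*: both media must obey a bound in a high $C^k$-norm, and often they must be close to begin with. Such hypotheses cannot be checked from the measurements. They leave open whether a very large or very oscillatory medium can produce almost the same data as a tame one, that is, whether the inverse of $\mathcal L$ is continuous at all. We show that it is, under the standard convexity hypothesis.

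### 1.1. Notation and background

Write $\partial_+SM$ for the inward pointing unit vectors at $\partial M$, including the tangential ones, and $\nu$ for the inward normal. Fix a reference pair $(g_0,\Phi_0)$ as above.

A smooth pair $(g,\Phi)$ is *admissible* if $g$ is non-trapping, has strictly convex boundary, and equals $g_0$ at the points of $\partial M$. The last condition can be arranged by a diffeomorphism whenever the induced boundary metrics agree. After embedding $\partial SM$ into a Euclidean space, $\mathcal L(g,\Phi)$ is a smooth vector-valued function on $\partial_+SM$.

**Definition 1.1** ([PSUZ]). An open set $O\subset M$ satisfies the *foliation condition* if it carries a smooth, strictly $g_0$-convex function $\rho$ such that $\{\rho\ge c\}$ is compact for every $c>\inf_O\rho$.

Every boundary point has such a neighbourhood. One can take $O=M$ if $g_0$ has non-negative curvature, or if $M$ is simply connected and has no focal points [PSUZ]. Let $\mathcal M_O\subset\partial_+SM$ be the open set of directions whose $g_0$-geodesic stays in $O$.

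Uhlmann and Vasy [UV] inverted the local X-ray transform by introducing an artificial boundary. Their method gave uniqueness under the foliation condition for conformal factors [SUV1], for potentials [PSUZ], and finally for general metrics [SUV2]. Conditional Hölder estimates were proved in [SUV1] for conformal factors that are a priori close, and by Bohr [Bo] for potentials in arbitrary $C^k$-balls. We do not know of a published stability estimate for general metrics under the foliation condition.

Under other geometric hypotheses there are estimates for metrics that are a priori close [SU2, BZ], and for potentials on simple surfaces [MNP]. The closest results without a priori bounds are Mukhometov's estimate for simple metrics in one conformal class [Mu] and Ivanov's Gromov–Hausdorff stability theorem for Euclidean regions [Iv]. For recent progress on uniqueness, see [P1, P2].

### 1.2. Main result

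For an admissible pair put
$$\Delta_k=\|\mathcal L(g,\Phi)-\mathcal L(g_0,\Phi_0)\|_{C^k(\mathcal M_O)}.$$

**Theorem 1.2.** *For $d\ge3$ and $r\ge0$ there is an integer $k=k(r,d)$ with the following property. Let $O$ satisfy the foliation condition for $g_0$, and let $K\subset O$ be compact. There are $\varepsilon,C>0$, depending only on $g_0,\Phi_0,O,K$ and $r$, such that every admissible pair with $\Delta_k\le\varepsilon$ satisfies*
$$\|\psi^*g-g_0\|_{C^r(K)}+\|\psi^*\Phi-\Phi_0\|_{C^r(K)}\le C\Delta_k. \tag{1.1}$$
*Here $\psi$ is a smooth embedding of a neighbourhood of $K$ into $M$ that fixes boundary points. If $K=M$, then $\psi$ is a diffeomorphism. If $g=g_0$, then $\psi=\mathrm{id}$.*

No norm of $g$ or $\Phi$ enters the constants, and $g$ is not assumed to admit a convex function. Taking $\Delta_k=0$ gives a new proof of lens rigidity under the foliation condition; the uniqueness theorem of [SUV2] is not used.

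Taking $g=g_0$ gives the following counterpart of the main theorem of [Bo].

**Corollary 1.3.** *Every smooth potential with $\|C_\Phi-C_{\Phi_0}\|_{C^k(\mathcal M_O)}\le\varepsilon$ satisfies*
$$\|\Phi-\Phi_0\|_{C^r(K)}\le C\|C_\Phi-C_{\Phi_0}\|_{C^k(\mathcal M_O)}.$$

A diagonal argument in $r$ gives continuity of the inverse.

**Corollary 1.4.** *Suppose $(M,g_0)$ admits a strictly convex function. If $(g_j,\Phi_j)$ are admissible and $\mathcal L(g_j,\Phi_j)\to\mathcal L(g_0,\Phi_0)$ in $C^\infty$, then $\psi_j^*(g_j,\Phi_j)\to(g_0,\Phi_0)$ in $C^\infty$ for suitable boundary-fixing diffeomorphisms $\psi_j$.*

We make no attempt to optimise $k$. In particular, the data norm in (1.1) is stronger than the $L^2$-norm in the conditional estimate of [Bo].

### 1.3. Key ideas and structure

Suppose the two pairs are close on $\{\rho\ge c\}$. We want to deduce from the data that they are much closer *on the same set and in the same norm*. Then $c$ can be lowered continuously.

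The weights $e^{-F/(\rho-c)}$ of [UV] do not allow this, since they vanish to infinite order at the artificial boundary $\{\rho=c\}$. In Sections 2 and 3 we prove linear estimates with a weight that vanishes only to the fixed order $d+2$. Applied to derivatives of a large order $s$, they control $s-2d-4$ derivatives up to the artificial boundary. The nonlinear terms require control of only about $s/2$ derivatives, so the argument closes.

For metrics there is also the gauge, which normally costs derivatives. In Section 4 we identify the two manifolds by Cartan development and regard the coframe, the connection and the curvature as separate unknowns. The Jacobi equation contains them without derivatives. The resulting X-ray transform of the curvature is elliptic without any gauge condition, and the other two unknowns are recovered by integration.

Section 5 proves the theorem and Section 6 gives a statistical consequence. Boundary determination is treated in the appendix.

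Several tools are borrowed. The pseudo-linearisation comes from [SU1]. A large parameter that removes the need for layer stripping appears in [Va]. Proving an estimate by rescaling and a Liouville theorem follows [Si], and the use of complex ellipticity follows [Sm].

## 2. Forward estimates

### 2.1. The geometry

Let $z\in O$, and suppose $d\rho_z(w)\ge0$ for all $w$ pointing into $M$. Then $\rho$ increases along every geodesic from $z$, so these geodesics cannot leave $O$. Since they cover $M$, it follows that $O=M$ and that $z$ is the minimum point of $\rho$.

Until Section 5.3 we assume that $K\subset\{\rho>c_0\}$ with $c_0>\inf\rho$. By the preceding remark this can be arranged unless $O=M$. Fix $c_*\in(\inf\rho,c_0)$. The same remark and a partition of unity give a vector field $Z$ near $\{\rho\ge c_*\}$ that satisfies $Z\rho=1$ and points strictly outward on $\partial M$.

Extend $g_0$ to a complete metric on $\hat M=M\cup(\partial M\times[0,\infty))$ whose slices are strictly convex [Bo, Lemma 7.1 and its proof]. Geodesics leaving $M$ then never return. Put $M_\delta=M\cup(\partial M\times[0,\delta])$, and extend $\Phi_0,\rho,Z$. For small $\delta$ and a suitable compact set $\Sigma\subset O\cap\partial M$, the sets
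$$\Omega_c=\{z\in O\cup(\Sigma\times[0,\delta]):\rho(z)\ge c\},\qquad c\ge c_*,$$
are compact and are bounded only by $\{\rho=c\}$ and $\partial M_\delta$. On them $\rho$ is strictly convex, $Z\rho=1$, and $Z$ crosses the slices outward.

Label each integral curve of $Z$ by its endpoint $y\in\partial M_\delta$. A finite atlas in $y$ gives coordinates $(\rho,y)$ with $Z=\partial_\rho$. The choice of chart will affect only constants.

In Sections 2 and 3, $\bar g$ is any smooth metric on $\Omega_{c_*}$ in a small $C^{r_0}$-neighbourhood of $g_0$. Here $r_0$ is a sufficiently large integer depending only on $d$. For $c\ge c_0$ let
$$\Gamma_c=\{p=(z,\omega):z\in\Omega_c,\ |\omega|_{\bar g}=1,\ d\rho(\omega)=0\}.$$
Until it leaves $M_\delta$, the $\bar g$-geodesic $\gamma_p$ satisfies
$$\rho(\gamma_p(t))-\rho(z)\asymp t^2. \tag{2.1}$$
So it stays in $\Omega_c$ until then, and it leaves in bounded time. For $u\in C^\infty(\Omega_c)$ vanishing outside $M$, define
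$$I_Wu(p)=\int W(p,t)\,u(\gamma_p(t))\,dt,\qquad I=I_1.$$

### 2.2. Boxes and weighted norms

Given $z_0=(\rho_0,y_0)$ and a scale $H$, use the variables
$$X=(\rho-\rho_0)/H,\qquad Y=(y-y_0)/\sqrt H,\qquad t/\sqrt H. \tag{2.2}$$
Let $\kappa>0$ be the restriction of $\operatorname{Hess}_{\bar g}\rho(z_0)$ to $\ker d\rho$. The rescaled Christoffel symbols are $\Gamma^X_{ab}=-\kappa_{ab}+O(\sqrt H)$ for tangential indices $a,b$, and $O(\sqrt H)$ otherwise. These bounds hold with derivatives on bounded sets.

As $H\to0$ we therefore obtain a flat connection, with affine coordinates
$$\big(X-\tfrac12\kappa(Y,Y),\ Y\big). \tag{2.3}$$
The curves $\gamma_p$ converge to the straight lines of this *flat model* that are not parallel to the $X$-axis.

Let $\lambda\ge1$ be large, and set
$$x=\rho-c,\qquad h=\frac{x}{1+\lambda x},\qquad w=x^Ne^{\lambda x},\qquad N=d+2.$$
Both $h$ and $w$ increase with $x$. They change by bounded factors when $x$ changes by at most $3h/4$. For $X\ge0$,
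$$h(x+hX)\le(1+X)h(x),\qquad w(x+hX)\gtrsim(1+X)^Nw(x). \tag{2.4}$$
Indeed, with $L=1+\lambda x$ the ratio of the weights is $(1+X/L)^Ne^{X(1-1/L)}$, and one distinguishes $L\le2$ from $L\ge2$. Unless indicated, constants are independent of $\lambda$, $c$ and $\bar g$.

For $z_0\in\Omega_c\cap M_{\delta/2}$ with $x(z_0)>0$, use (2.2) with $H=h(z_0)$ and let $B(z_0)=\{|X|<1/4,\ |Y|<1\}$. For $\sigma\ge0$, functions $u$ as above, and functions $D$ on $\Gamma_c$, put
$$[u]_\sigma=\sup_{z_0}\,wh^{\sigma/2}\|u\|_{L^2(B(z_0))},\qquad
[\![D]\!]_\sigma=\sup_{z_0}\,wh^{(\sigma-1)/2}\|D\|_{H^{1/2}(B(z_0)\times S^{d-2})}.$$
Here $w$ and $h$ are evaluated at $z_0$, and the norms are taken in the rescaled variables. Since $h\le1/\lambda$,
$$[u]_{\sigma+1}\le\lambda^{-1/2}[u]_\sigma. \tag{2.5}$$

**Lemma 2.1.** $[u]_\sigma\lesssim[Zu]_{\sigma+2}$.

*Proof.* Write $u=-h\int_X^\infty Zu\,dX'$ on $B(z_0)$. Consider the translate of $B(z_0)$ by $i/4$ in the $X$-direction. By (2.4), the rescaled $L^2$-norm of $Zu$ on it is
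$$\lesssim(1+i)^{(d+1)/4-N}\,w^{-1}h^{-(\sigma+2)/2}[Zu]_{\sigma+2}.$$
The power $(d+1)/4$ accounts for the larger volume of the boxes there. Sum over $i\ge0$. ∎

### 2.3. Bounds for weighted transforms

We use the following standard fact [FSU, §4]. Suppose $(p,t)\mapsto(\gamma_p(t),\text{direction of }\dot\gamma_p(t))$ is a diffeomorphism onto an open set, the weights have compact support, and there are no conjugate points. Then $I_{W'}^*I_W$ is a pseudodifferential operator of order $-1$. Its principal symbol at $\xi$ is the integral of $W'^*W$ over the directions in $\ker\xi$, against a positive density. The associated estimates involve only finitely many derivatives of the curves and weights. This determines our choice of $r_0$.

It follows that $I_W:H^{-1/2}\to L^2$ and $I_W^*:L^2\to H^{1/2}$ are bounded. Differentiating under the integral and interpolating gives
$$I_W:L^2\to H^{1/2},\qquad I_W^*:H^{1/2}\to H^1. \tag{2.6}$$
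A partition of unity in $t$ shows that (2.6) also holds when there are conjugate points. Our family has the required diffeomorphism property because $\rho$ is strictly convex.

**Proposition 2.2.** *Let $W=t^jW_1$, where $0\le j\le3$ and $W_1$ is bounded in $C^{r_0}$. Then*
$$[\![I_Wu]\!]_\sigma\lesssim[u]_{\sigma+j}.$$
*On the box at $z_0$, the part of the integral smoothly cut off to $|t|\gtrsim R\sqrt{h(z_0)}$ obeys the same bound with an additional factor $R^{-1}$.*

*Proof.* Extend $W_1$ across $\{\rho=c\}$ with comparable norm. Fix $z_0$, and split the integral smoothly into the ranges $|t|\lesssim\sqrt h$ and $|t|\asymp\sqrt H$, where $H=4^ih$.

For each piece apply (2.6) in the variables (2.2) at scale $H$, taking $H=h$ for the first piece. The constants are uniform: for small $H$ the geometry is close to the flat model, and for $H\asymp1$ no rescaling is needed. The factor $t^jdt$ contributes $H^{(1+j)/2}$.

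By (2.1), for large $H/h$ the piece involves $u$ only where $\rho-\rho_0\asymp H$. Covering that region by boxes and using (2.4), the root mean square of $u$ there is
$$\lesssim(H/h)^{-N}w^{-1}h^{-(\sigma+j)/2}[u]_{\sigma+j}.$$
For bounded $H/h$ this bound is immediate. Returning from scale $H$ to scale $h$ in the $H^{1/2}$-norm costs at most $(H/h)^{(d+1)/4}$. The piece therefore contributes
$$\lesssim(H/h)^{(1+j)/2+(d+1)/4-N}[u]_{\sigma+j}\le(H/h)^{-2}[u]_{\sigma+j}.$$
Summing over $i$ proves both assertions. ∎

## 3. Linear stability up to the artificial boundary

Let $S$ be a field of algebraic curvature tensors on $\Omega_c$ that vanishes outside $M$. For $p=(z,\omega)\in\Gamma_c$ and $J_0,K_0\in T_z\hat M$, define
$$\mathcal RS(p)(J_0,K_0)=\int S(J,\dot\gamma_p,\dot\gamma_p,K)\,dt.$$
Here $J,K$ are the Jacobi fields along $\gamma_p$ with initial values $J_0,K_0$ and zero initial covariant derivative.

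The *degree* of a component of $S$ or $\mathcal RS$ in the coordinates $(\rho,y)$ is its number of $\rho$-indices. For nonzero components it is $0$, $1$ or $2$. Put
$$[S]=\sum_a[S_a]_{\deg a},\qquad[\![\mathcal RS]\!]=\sum_a[\![(\mathcal RS)_a]\!]_{\deg a}.$$
Up to a common factor, these powers of $h$ are the ones produced by the rescaling (2.2).

**Theorem 3.1.** *For all sufficiently large $\lambda$, uniformly in $c$ and $\bar g$,*
$$[u]_0\lesssim[\![Iu]\!]_0,\qquad[S]\lesssim[\![\mathcal RS]\!].$$

The proof uses one algebraic fact, valid over $\mathbb R$ and over $\mathbb C$:
$$\xi\ne0\ \text{ and }\ S(J,v,v,J)=0\ \text{ for all }J\text{ and all }v\in\ker\xi\quad\Longrightarrow\quad S=0. \tag{3.1}$$
Indeed, every two-plane meets $\ker\xi$ nontrivially, and a curvature tensor is determined by its values on two-planes.

We first treat the flat model, where $J$ and $K$ are constant in the coordinates (2.3).

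**Lemma 3.2.** *Let $S$ be a function or a curvature tensor field on $\{X>-1/2\}$. Suppose its affine components are integrable on every set*
$$\{X\ge a+\epsilon|Y-Y_0|^2\},\qquad a>-1/2,\ \epsilon>0. \tag{3.2}$$
*If its transform vanishes on almost every line contained in $\{X>-1/2\}$, then $S=0$.*

*Proof.* Fix a point of the domain and an affine two-plane through it that is tangent to the level set of $X$. This is possible because $d\ge3$. All nearby two-planes lie in one set of the form (3.2).

Mollify in the affine coordinates. The mollified field is integrable on each of these planes, and its transform vanishes on every line in them. For a function, the Fourier slice theorem finishes the proof.

For a tensor, apply the Fourier slice theorem to $q=S(J,\cdot,\cdot,J)$ on a plane spanned by $a$ and $b$. It gives
$$\partial_a^2q(b,b)-2\partial_a\partial_bq(a,b)+\partial_b^2q(a,a)=0. \tag{3.3}$$
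Now remove the mollifier. Near the chosen point, (3.3) holds in distributions for an open set of pairs $(a,b)$. Being polynomial in $(a,b)$, it holds for all pairs.

Thus $S$ solves a homogeneous constant coefficient system on the connected set $\{X>-1/2\}$. The symbol of this system consists of the expressions $S(J,v,v,J)$ with $v=\xi(a)b-\xi(b)a$. By (3.1) it is injective for every complex $\xi\ne0$.

By the Nullstellensatz, the ideal of its maximal minors contains all monomials of some degree. By Cramer's rule, all derivatives of $S$ of that order vanish. So $S$ is a polynomial, and integrability on (3.2) forces $S=0$. ∎

*Proof of Theorem 3.1.* We treat $\mathcal R$; the scalar case is the same. Suppose the estimate fails. Then there are $\lambda_j\to\infty$ and $c_j,\bar g_j,S_j$ with
$$[S_j]=1,\qquad[\![\mathcal R_jS_j]\!]\to0.$$
Choose a box $B(z_j)$ that carries a fixed fraction of $[S_j]$. Rescale at the scale $h(z_j)\to0$, and multiply the components of degree $n$ by $w(z_j)h(z_j)^{n/2}$.

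We keep the notation $S_j,\mathcal R_j$ for the rescaled objects. On the fixed box $B$ we have $\|S_j\|_{L^2(B)}\gtrsim1$, while $\mathcal R_jS_j\to0$ in $H^{1/2}_{\rm loc}$. Along a subsequence the geometry converges to a flat model, and $S_j\rightharpoonup S$ in $L^2_{\rm loc}(\{X>-1/2\})$.

*The limit vanishes.* By (2.4), the root mean square of the $(X,Y)$-components of $S$ on $\{X\asymp H,\ |Y|\lesssim\sqrt H\}$ is $O(H^{-N})$ for $H\ge1$. This region has volume $O(H^{(d+1)/2})$, and passing to affine components costs at most a factor $H$. Since $N>(d+3)/2$, the integrability hypothesis of Lemma 3.2 holds.

Let $\mathcal R_j^R$ be the transform smoothly cut off to $|t|\lesssim R$. Its weights are covered by Proposition 2.2. Indeed, the $\rho$-component of $\dot\gamma$ vanishes at $t=0$, and so does that of $J$ or $K$ when its initial value is tangential. Hence
$$\text{a component of }S\text{ of degree }n\text{ enters a component of }\mathcal RS\text{ of degree }\sigma\text{ with a factor }t^{(n-\sigma)_+}. \tag{3.4}$$
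For every compactly supported cutoff $\chi$ in the parameter $p$, we conclude that
$$\limsup_j\|\chi\mathcal R_j^RS_j\|_{H^{1/2}}\lesssim_\chi R^{-1}. \tag{3.5}$$
Letting $j\to\infty$ and then $R\to\infty$ shows that the model transform of $S$ vanishes. Hence $S=0$, and $S_j\to0$ in $H^{-1}_{\rm loc}$ by Rellich's theorem.

*The convergence is strong on $B$.* Take $\chi\ge0$ equal to one near $\bar B\times S^{d-2}$, and fix a large $R_0$. At each point of $\bar B$, the lines with $\chi=1$ cover a neighbourhood of the directions tangent to $\{X=\text{const}\}$. Since $d\ge3$, this neighbourhood meets every hyperplane $\ker\xi$ in a nonempty open set.

By (3.1), the operator $(\mathcal R_j^{R_0})^*\chi\mathcal R_j^{R_0}$ is therefore elliptic of order $-1$ near $\bar B$, uniformly for large $j$. Replacing its last factor by $\mathcal R_j^R$ changes it near $\bar B$ by a smoothing operator, because the flat model has no conjugate points. The elliptic estimate and (2.6) give, for large $j$,
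$$\|S_j\|_{L^2(B)}\le C\|\chi\mathcal R_j^RS_j\|_{H^{1/2}}+C_R\|\chi_RS_j\|_{H^{-1}}.$$
Here $\chi_R$ is a compactly supported cutoff, and $C$ is independent of $R$. By (3.5), $\limsup_j\|S_j\|_{L^2(B)}\lesssim R^{-1}$ for every $R$. This contradicts $\|S_j\|_{L^2(B)}\gtrsim1$. ∎

## 4. The gauge and the pseudo-linearisation

Fix integers $q\ge r$ and $s$ with
$$s=q+2d+4,\qquad q\ge\tfrac12(s+1)+r_0+3. \tag{4.1}$$
Any sufficiently large $q$ will do. Let $l$ be large compared with $s$.

By Lemma 7.1 we may assume, after a change of coordinates, that $(g,\Phi)$ agrees to infinite order near $\Sigma$ with a smooth pair $(g_1,\Phi_1)$ satisfying
$$\|(g_1,\Phi_1)-(g_0,\Phi_0)\|_{C^l(M)}\lesssim\Delta_k.$$
It suffices to compare $(g,\Phi)$ with $(g_1,\Phi_1)$. Their data differ by $O(\Delta_k)$ in $C^{2s+4}(\mathcal M_O)$, and all constants below are uniform in $(g_1,\Phi_1)$.

Extend $(g_1,\Phi_1)$ to $\hat M$ with the same bound, so that it equals $(g_0,\Phi_0)$ outside $M_{\delta/2}$. Extend $(g,\Phi)$ smoothly so that it equals $(g_1,\Phi_1)$ on $\Omega_{c_*}\setminus M$ and outside $M_{\delta/2}$. From now on, $\nabla$ and $R$ denote the connection and the curvature of $g_1$.

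### 4.1. Cartan development

Define $\psi:\Omega_{c_0}\to\hat M$ and linear isometries $P_z:(T_z\hat M,g_1)\to(T_{\psi(z)}\hat M,g)$ by
$$d\psi(Z)=PZ,\qquad P\text{ is parallel along }Z,\qquad(\psi,P)=(\mathrm{id},\mathrm{id})\text{ on }\partial M_\delta.$$
These are ordinary differential equations along $Z$. Since $g$ is complete, they have a smooth solution on all of $\Omega_{c_0}$. Outside the interior of $M$, both $\psi$ and $P$ are the identity. If $g=g_0$, we take $g_1=g_0$, and they are the identity everywhere.

Put $e=P^{-1}d\psi$. Write the connection of $g$, pulled back by $(\psi,P)$, as $\nabla+A$. Write its curvature tensor, pulled back by $P$, as $R+S$. Then $eZ=Z$ and $A(Z)=0$. Inserting $Z$ into the two structure equations gives
$$\begin{aligned}
(\nabla_Ze)V&=A(V)Z-(e-\mathrm{id})\nabla_VZ,\\
(\nabla_ZA)(V)&=(R+S)(Z,eV)-R(Z,V)-A(\nabla_VZ).
\end{aligned} \tag{4.2}$$

Where $e$ is invertible, our unknown is
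$$f=(b,S,F),\qquad b=(e^{-1}-\mathrm{id},\ A\circ e^{-1}),\qquad F=\Phi\circ\psi-\Phi_1.$$
It vanishes outside $M$. For a small fixed $\eta>0$, consider the hypothesis
$$e\text{ is invertible on }\Omega_c\quad\text{and}\quad\|f\|_{C^q(\Omega_c)}\le\eta. \tag{H$_c$}$$

Under $(\mathrm H_c)$, the metric $\bar g=\psi^*g=g_1(e\,\cdot,e\,\cdot)$ is close to $g_0$ on $\Omega_c$. It has an extension across $\{\rho=c\}$ with the same property, so Sections 2 and 3 apply to it. Moreover, (4.2) takes the form
$$\nabla_Zb=\mathcal N(z,b,S),\qquad\mathcal N\text{ smooth},\quad\mathcal N(z,0,0)=0. \tag{4.3}$$

### 4.2. The relative scattering map

Consider points $\zeta=(z,v,J,Q,U)$ with $v,J,Q\in T_z\hat M$, $|v|_{g_1}=1$ and $U\in\mathrm{Gl}(m,\mathbb C)$. With $D=\nabla_t+A(\dot z)$, the geodesic, Jacobi and transport equations of $(g,\Phi)$ become
$$\dot z=e^{-1}v,\quad Dv=0,\quad DJ=Q,\quad DQ=-(R+S)(J,v)v,\quad\dot U=-(\Phi_1+F)U. \tag{4.4}$$
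The generator is $\mathbf X(\zeta)+\mathbf Y(\zeta)f(z)$, where $\mathbf X$ and $\mathbf Y$ depend only on $(g_1,\Phi_1)$. It is affine in $f$ and contains no derivative of $f$. Denote its flow by $\Theta_f^t$, and the flow of $\mathbf X$ by $\Theta^t$.

Assume $(\mathrm H_c)$. Let $\zeta(t)$ be a trajectory over $\gamma_p$, $p\in\Gamma_c$, with $\zeta(0)$ in a fixed compact set. Choose $T$ so that all such trajectories lie outside $M_\delta$ for $|t|\ge T$. Then $\xi(t)=\Theta^{-t}\zeta(t)$ solves
$$\dot\xi=\mathcal Y_t(\xi):=d\Theta^{-t}\,\mathbf Y(\Theta^t\xi)\,f(\pi\Theta^t\xi), \tag{4.5}$$
where $\pi$ is the base projection. In particular, $\xi(t)$ stays within $O(\eta)$ of $\zeta(0)$, and we may work in one chart. Let $\mathcal S$ be the flow map of (4.5) from time $-T$ to time $T$.

**Lemma 4.1.** *Assume $(\mathrm H_c)$, with $\eta$ and $\Delta_k$ small. Then $\psi$ maps $\Omega_c\cap M^{\rm int}$ into $M^{\rm int}$. If the base point of $p$ lies in $\{\rho>c\}$, all derivatives of $\mathcal S-\mathrm{id}$ of order at most $s+1$ are $O(\Delta_k)$ at $\xi(-T)$.*

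*Proof.* If $\gamma_p$ misses $M$, then $\mathcal S=\mathrm{id}$ near $\xi(-T)$. Otherwise $\gamma_p$ enters $M$ at some $\beta\in\partial_+SM$. It is $O(\eta+\Delta_k)$-close to the $g_0$-geodesic through $\beta$. Since $c_*<c_0$, the direction $\beta$ lies in a fixed compact subset of $\mathcal M_O$.

The image $\psi\circ\gamma_p$ is the $g$-geodesic through $\beta$. By closeness of the data, after its first exit from $M$ it stays in the region where $g=g_1$, and so it never returns. Since $\psi$ is the identity outside $M^{\rm int}$, this exit occurs at the same time as that of $\gamma_p$. Every point of $\Omega_c$ lies on some $\gamma_p$, so the first assertion follows.

It also follows that the $(z,v)$-part of $\mathcal S$ is
$$\Theta^t\beta\longmapsto\Theta^{t-\tau_g(\beta)}\alpha_g(\beta).$$
The $U$-part is expressed in the same way through $C_\Phi$. Composed with $\mathcal B(\beta,t)=\Theta^t\beta$, these parts of $\mathcal S-\mathrm{id}$ are therefore $O(\Delta_k)$ in $C^{2s+4}$.

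By Santaló's formula, the Jacobian of $\mathcal B$ is a nonvanishing multiple of $\langle v,\nu\rangle$. For a smooth function $u$ and a vector field $V$, Cramer's rule gives
$$(Vu)\circ\mathcal B=\langle v,\nu\rangle^{-1}V'(u\circ\mathcal B)$$
with $V'$ smooth. The left side is smooth, so the numerator vanishes where $\langle v,\nu\rangle=0$, and the division costs one derivative. Thus each derivative of $u$ is controlled by two derivatives of $u\circ\mathcal B$.

Since $\mathcal S$ is smooth, this bounds the $(z,v,U)$-part in $C^{s+2}$. The $(J,Q)$-part is the differential of the $(z,v)$-part, extended by homogeneity to non-unit vectors. It is therefore bounded in $C^{s+1}$. ∎

## 5. Proof of the stability estimate

### 5.1. Improving the hypothesis

**Proposition 5.1.** *If $(\mathrm H_c)$ holds and $\Delta_k$ is small, then $\|f\|_{C^q(\Omega_c)}\le C\Delta_k$, with $C$ independent of $c$ and of $(g,\Phi)$.*

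*Proof.* Evaluate the four curvature slots of $\nabla^jS$ on the frame $(Z,e\partial_y)$. Let $(\nabla^jS)_n$ denote the components with $n$ entries $Z$ in those slots; derivative slots are not counted. Put
$$E'=[\nabla^sF]_0+\sum_{n=0}^2[(\nabla^sS)_n]_n,\qquad E=E'+[\nabla^sb]_0.$$
These quantities are finite because $f$ is smooth.

**Step 1: lower derivatives.** We have $[\nabla^sf]_2\lesssim E$. Lemma 2.1, applied in a frame parallel along $Z$, and (2.5) give
$$[\nabla^{s-1}f]_0\lesssim E,\qquad[\nabla^jf]_0\lesssim\lambda^{-1}E\quad(j\le s-2). \tag{5.1}$$
We also claim that
$$[\nabla^{s-1}b]_0+[\nabla^{s-1}F]_0+\sum_n[(\nabla^{s-1}S)_n]_{(n-1)_+}\lesssim\lambda^{-1/2}E. \tag{5.2}$$
For $n=2$ this follows from (5.1) and (2.5). For $n\le1$, Lemma 2.1 gives
$$[(\nabla^{s-1}S)_n]_0\lesssim[(\nabla^sS)_n]_2+[\nabla^{s-1}S]_2\lesssim\lambda^{-1/2}E,$$
where the second term comes from differentiating the frame. The same argument applies to $b$ and $F$.

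Now differentiate (4.3) $s$ times. In each resulting product at most one factor has order greater than $s/2$, and the others are bounded by $(\mathrm H_c)$. Hence $|\nabla_Z\nabla^sb|\lesssim\sum_{j\le s}|\nabla^jf|$. Lemma 2.1 yields
$$[\nabla^sb]_0\lesssim\sum_{j\le s}[\nabla^jf]_2\lesssim E'+\lambda^{-1}E. \tag{5.3}$$

**Step 2: differentiating the data.** Choose $V_1,\dots,V_s$ from a fixed finite family of vector fields that spans every tangent space. Let $G(t,t')$ be the linearised flow of (4.5) along $\xi(t)$. Lift $V_i$ to a vector $a_i$ at $\zeta(0)$, and put $a_i(t)=G(t,0)a_i$. We claim that
$$\begin{aligned}
&G(0,T)\,d^s\mathcal S\big(a_1(-T),\dots,a_s(-T)\big)\\
&\qquad=\int G(0,t)\,d^s\mathcal Y_t\big(a_1(t),\dots,a_s(t)\big)\,dt+\sum_{j=2}^{s-1}\int W_j(p,t)\,d^j\mathcal Y_t\,dt,
\end{aligned} \tag{5.4}$$
where the derivatives of $\mathcal Y_t$ are taken at $\xi(t)$ and the weights $W_j$ are bounded in $C^{r_0+3}$.

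To see this, differentiate (4.5) $s$ times with respect to $\xi(-T)$, and solve each variational equation by variation of constants. The result is a finite sum of iterated integrals. Each contains propagators $G$ and factors $d^{j_1}\mathcal Y,\dots,d^{j_n}\mathcal Y$, with $j_i\ge2$ and $\sum(j_i-1)=s-1$.

The only term with $n=1$ is the first integral in (5.4). In every other term, select a factor of maximal order and integrate in its time variable last. The remaining factors have order at most $(s+1)/2$. By (4.1) and $(\mathrm H_c)$, they combine into a weight with the stated bound.

By Lemma 4.1, the left side of (5.4) is $O(\Delta_k)$ in $C^1$ as a function of $p$. Its norms $[\![\cdot]\!]_\sigma$ are therefore at most $C_\lambda\Delta_k$.

**Step 3: the curvature.** Let $J_0,K_0$ be coordinate vectors at $z$, of which $\sigma$ equal $\partial_\rho$. Take
$$\zeta(0)=(z,e\omega,eJ_0,0,\mathrm{id}),$$
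and pair the $Q$-component of (5.4) with $eK_0$. Let $K(t)$ solve the Jacobi equation in (4.4) with $K(0)=eK_0$ and $DK(0)=0$. We sort the terms on the right by the number of derivatives falling on $f$.

*Terms with $s$ derivatives.* These come from
$$d\Theta_f^{-t}\,\mathbf Y(\zeta(t))\,\nabla^sf\big(\tilde V_1(t),\dots,\tilde V_s(t)\big),$$
where $\tilde V_i(t)=\pi_*d\Theta^ta_i(t)=V_i(\gamma_p(t))+O(t)$. Since the Wronskian of two Jacobi fields is constant, the contribution of $S$ is exactly
$$-\int\big(\nabla^sS(\tilde V_1,\dots,\tilde V_s)\big)(J,v,v,K)\,dt.$$
Replacing $\tilde V_i$ by $V_i$ gives $-\mathcal RS'(J_0,K_0)$, where
$$S'=e^*\big(\nabla^sS(V_1,\dots,V_s)\big)$$
is a field of algebraic curvature tensors. The error has the factors in (3.4) and one further factor $t$.

The potential $F$ does not affect $Q$. The coefficient of $\nabla^sb$ vanishes at $t=0$, because $b$ enters the equation for $\nabla_tQ$ only through $A(\dot z)Q$, and $Q(0)=0$.

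By Proposition 2.2 and (2.5), these errors have $[\![\cdot]\!]_\sigma$-norm $O(\lambda^{-1/2}E)$.

*Terms with $s-1$ derivatives.* Here $S$ occurs as $(\nabla^{s-1}S)(J,v,v,K)$, with at most one of the four arguments replaced by another vector. Indeed, in the first integral of (5.4) only one derivative is left to fall on the arguments. In the term with $j=s-1$, the expression $(\nabla^{s-1}S)(J,v)v$ is intact, and only the vector paired with it changes.

A component of degree $n$ therefore carries a factor $t^{(n-1-\sigma)_+}$. By Proposition 2.2 and (5.2), all terms of order $s-1$ have norm $O(\lambda^{-1/2}E)$.

*Terms with fewer derivatives.* These are $O(\lambda^{-1}E)$ by Proposition 2.2 and (5.1).

Altogether,
$$[\![\mathcal RS']\!]\le C_\lambda\Delta_k+C\lambda^{-1/2}E. \tag{5.5}$$

**Step 4: the potential.** Use (5.4) for the system (4.4) without the variables $J,Q$. The tensor $S$ does not occur in this system. Take $U(0)=\mathrm{id}$ and consider the $U$-component. The leading contribution of $F$ is
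$$-\int U^{-1}\,\nabla^sF(\tilde V_1,\dots,\tilde V_s)\,U\,dt.$$
Here $U=\mathrm{id}+O(t)$, and the coefficient of $\nabla^sb$ again vanishes at $t=0$. As in Step 3,
$$[\![I(\nabla^sF(V_1,\dots,V_s))]\!]_0\le C_\lambda\Delta_k+C\lambda^{-1/2}E. \tag{5.6}$$

**Step 5: conclusion.** Apply Theorem 3.1 to (5.5) and (5.6) for all choices of the $V_i$, and add (5.3). This gives
$$E\le C_\lambda\Delta_k+C\lambda^{-1/2}E.$$
Fix $\lambda$ so large that the last term is absorbed. Then $E\lesssim\Delta_k$.

Sobolev embedding on each box now gives
$$|\nabla^jf|\lesssim\Delta_k\,x^{-N-1}\qquad(j\le s-d).$$
Integrating $N+2$ times along $Z$, starting outside $M$, removes the singular factor. Hence $|\nabla^jf|\lesssim\Delta_k$ on $\Omega_c$ for all $j\le s-d-N-2=q$. ∎

### 5.2. The continuity argument

Choose $\varepsilon$ so that $C\varepsilon\le\eta/2$ in Proposition 5.1. For large $c$, the set $\Omega_c$ misses $M$ and $(\mathrm H_c)$ is trivial.

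The fields $e,A,S,F$ are smooth on $\Omega_{c_0}$ and do not depend on $c$. Every point of $\Omega_c\cap M$ can be moved along $Z$ to slightly higher levels of $\rho$. Hence the set of $c\ge c_0$ for which $(\mathrm H_c)$ holds is closed. It is also open, because Proposition 5.1 improves $\eta$ to $\eta/2$.

So $(\mathrm H_{c_0})$ holds, and $\|f\|_{C^q(\Omega_{c_0})}\lesssim\Delta_k$. Since $\psi^*g=g_1(e\,\cdot,e\,\cdot)$ and $\psi^*\Phi=\Phi_1+F$, this proves (1.1).

The map $\psi$ is a local diffeomorphism, and by Lemma 4.1 it sends interior points to interior points. It remains to prove injectivity. Suppose $\psi(z)=\psi(z')$ for two interior points. Choose a unit vector at the image point whose lifts at $z$ and $z'$ both satisfy $d\rho\ge0$. This is possible because two closed half-spaces share a nonzero vector.

The two lifted geodesics stay in $\Omega_{c_0}$ until they reach $\partial M$, which happens exactly when their common image does. There $\psi$ and $d\psi$ are the identity. So the lifts coincide, and $z=z'$.

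### 5.3. Full data

It remains to treat $O=K=M$. Composing $\rho$ with a diffeomorphism close to the identity gives a strictly convex function $\rho'$ with a different minimum point, as in [Bo, §5.1]. Choose $c_0,c_0'$ slightly above the two minima, and $\epsilon>0$, so that
$$\{\rho\le c_0+3\epsilon\}\subset\{\rho'>c_0'\}.$$
The case already proved gives embeddings $\psi_1$ of $\{\rho\ge c_0\}$ and $\psi_2$ of $\{\rho'\ge c_0'\}$ that satisfy (1.1) in $C^{r+2}$.

Every point of $L=\{\rho\ge c_0+\epsilon,\ \rho'\ge c_0'\}$ is joined to $\partial M$ within $L$ by a $g_0$-geodesic: choose a direction with $d\rho\ge0$ and $d\rho'\ge0$. Where it is defined, $\chi=\psi_1^{-1}\psi_2$ is an isometry from $\psi_2^*g$ to $\psi_1^*g$. Its one-jet is the identity on $\partial M$, and
$$\partial_i\partial_j\chi^a=\Gamma^{b}_{ij}(\psi_2^*g)\,\partial_b\chi^a-\big(\Gamma^{a}_{bc}(\psi_1^*g)\circ\chi\big)\,\partial_i\chi^b\,\partial_j\chi^c.$$
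Gronwall's inequality along these geodesics shows that $\chi$ is defined on all of $L$ and is $O(\Delta_k)$-close to the identity in $C^1$. The equation then gives the same bound in $C^{r+1}$.

Interpolating along short $g_0$-geodesics gives a map $\tilde\chi=\mathrm{id}+O(\Delta_k)$ in $C^{r+1}$ that fixes boundary points, equals $\chi$ where $c_0+\epsilon\le\rho\le c_0+2\epsilon$, and is the identity where $\rho\ge c_0+3\epsilon$. Define $\psi=\psi_2$ on $\{\rho\le c_0+2\epsilon\}$ and $\psi=\psi_1\circ\tilde\chi$ elsewhere.

Then (1.1) holds on $M$. The map $\psi$ is a local diffeomorphism of $M$ that fixes the boundary and preserves the interior. It is therefore a covering with one sheet. This completes the proof of Theorem 1.2. ∎

## 6. Statistical application

In the consistency proofs of [MNP, Bo], the prior confines the posterior to a $C^k$-ball of potentials, where a conditional estimate applies. Theorem 1.2 shows that it is enough to smooth the observations, even if the metric is unknown as well.

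Suppose $(M,g_0)$ admits a strictly convex function. We observe
$$Y_i=\mathcal L(g_0,\Phi_0)(X_i,V_i)+\epsilon_i,\qquad i=1,\dots,n,$$
with independent uniform directions and Gaussian noise. Let $\hat L_n$ be an estimator of the regression function whose $C^k$-error is $O_P(n^{-\gamma})$, where $k=k(r,d)$ and $0<\gamma<1/2$. Since the regression function is smooth, standard nonparametric estimators achieve this for any such $\gamma$; see [GN] for background.

Let $(\hat g_n,\hat\Phi_n)$ minimise $\|\mathcal L(g,\Phi)-\hat L_n\|_{C^k}$, up to an error $1/n$, over all admissible pairs. No penalty or norm constraint is imposed. A measurable choice can be made from a countable dense set of pairs.

**Corollary 6.1.** *With the infimum taken over boundary-fixing diffeomorphisms,*
$$\inf_\psi\Big(\|\psi^*\hat g_n-g_0\|_{C^r(M)}+\|\psi^*\hat\Phi_n-\Phi_0\|_{C^r(M)}\Big)=O_P(n^{-\gamma}).$$

*Proof.* For the estimated pair, $\Delta_k\le2\|\hat L_n-\mathcal L(g_0,\Phi_0)\|_{C^k}+1/n$. So Theorem 1.2 applies with probability tending to one. ∎

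## 7. Appendix: boundary determination

Recovery of boundary jets from lens data is classical; see [SU2] and the references in [SUV2]. We need a version without a priori bounds.

**Lemma 7.1.** *For every $l$ there is $k=k(l)$ with the following property. Let $\Sigma\subset O\cap\partial M$ be compact, and let $\Delta_k$ be sufficiently small. After pulling back $(g,\Phi)$ by a diffeomorphism that is the identity to first order on $\partial M$, there is an admissible pair $(g_1,\Phi_1)$ that agrees with $(g,\Phi)$ to infinite order on a boundary neighbourhood of $\Sigma$ and satisfies*
$$\|(g_1,\Phi_1)-(g_0,\Phi_0)\|_{C^l(M)}\lesssim\Delta_k.$$
*If $g=g_0$, no pull-back is needed and $g_1=g_0$.*

*Proof.* By uniqueness of collars, we may assume that $g$ and $g_0$ have the same boundary normal coordinates $(x,y)$ near $\partial M$. This does not change the data. Write the Taylor series as
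$$g\sim dx^2+\sum_jx^jg^{(j)},\qquad\Phi\sim\sum_jx^j\Phi^{(j)}.$$
Consider the direction $\theta\nu+\sqrt{1-\theta^2}\,\omega$, with $\omega$ a unit vector tangent to $\partial M$. Put $\kappa=-\frac12g^{(1)}(\omega,\omega)>0$. Then
$$x(t)=\theta t-\tfrac12\kappa t^2+O(\theta^3),\qquad\tau=2\theta/\kappa+O(\theta^2).$$
Thus $\partial_\theta\tau|_{\theta=0}$ determines $g^{(1)}$, and $g^{(1)}-g_0^{(1)}=O(\Delta_k)$ in $C^{k-1}$ near $\Sigma$.

Suppose $g$ and $g'$ have the same coefficients of order less than $j$, where $j\ge2$. Along these short geodesics, their equations for $\ddot x$ differ by
$$\tfrac j2x^{j-1}(g^{(j)}-g'^{(j)})(\omega,\omega)+O(\theta^{2j-1}),$$
and their equations for $\ddot y$ differ by $O(\theta^{2j-1})$. Integrate twice and use the exit slope $-\theta+O(\theta^2)$. This gives
$$\tau_g-\tau_{g'}=a_j\kappa^{-j-1}(g^{(j)}-g'^{(j)})(\omega,\omega)\,\theta^{2j-1}+O(\theta^{2j}), \tag{7.1}$$
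with a numerical constant $a_j>0$.

Similarly, suppose the metrics agree to infinite order and the potentials have the same coefficients of order less than $j$, where $j\ge0$. Then
$$C_\Phi-C_{\Phi'}=a_j'\kappa^{-j-1}(\Phi^{(j)}-\Phi'^{(j)})\,\theta^{2j+1}+O(\theta^{2j+2}),\qquad a_j'>0. \tag{7.2}$$
We use (7.1) and (7.2) only to identify derivatives at $\theta=0$, so the size of the remainders is irrelevant.

Now argue by induction on $j\le l$. Suppose the coefficients of $g-g_0$ of order less than $j$ are $O(\Delta_k)$ in a high norm. Add them to $g_0$, with fixed cutoffs, to obtain $g'$. Smooth dependence of geodesics on the metric shows that the data of $g'$ are $O(\Delta_k)$-close to those of $g_0$, and hence to those of $g$, with a finite loss of derivatives. Then (7.1) bounds the next coefficient on a slightly smaller neighbourhood of $\Sigma$. If $k$ is large enough, all coefficients of order at most $l$ are $O(\Delta_k)$ in $C^l$.

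By Borel's construction, the coefficients of order greater than $l$ can be added with an arbitrarily small change in the $C^l$-norm. If $\Delta_k=0$, the induction shows that they all vanish. This defines $g_1$. The same argument with (7.2) defines $\Phi_1$. ∎
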